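# The Relative Lie Algebra Complex of the Weil Representation and Beilinson's Regulator

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $X$ be a compact Shimura variety of dimension $n$ attached to a unitary group of signature $(n,1)$ over a CM field of degree at least four. We show that the Kudla–Millson cocycle for $\mathrm U(n,1)\times \mathrm U(r,r)$ is the first of an explicit sequence of cochains with values in the Fock model. From these cochains and a Koszul complex of theta series we construct extensions of $\mathbb Q(-r)$ by $H^i(X)$ in Nori's category of mixed motives, and we compute their regulators as theta lifts.

We deduce the surjectivity part of Beilinson's conjecture, in its formulation by mixed motives. We obtain it for all primitive cohomology when $r\ge n+2$. For tempered cohomology we obtain it at every twist beyond the center, under conditions which hold after twisting by a character. This covers elliptic curves over totally real fields parametrized by Shimura curves. When $2r=n+2$ the classes come from $K_1$, and the Hodge-$\mathcal D$ conjecture for $K_1$ of compact Picard modular surfaces follows.

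# Chapter 1: Introduction

### 1.1 Results for large $r$

Let $F$ be totally real of degree $d\ge2$ and let $E/F$ be a CM extension. For each real place $v$ of $F$ fix an embedding $E\to\mathbb C$ above it. Take a hermitian space over $E$ of dimension $k=n+1\ge 2$, of signature $(n,1)$ at one real place and positive definite at the others. Let $X$ be its Shimura variety at a neat level $U$. It is smooth and projective over $E$, and each $X_v=X\otimes_{E,v}\mathbb C$ is a union of quotients of the complex $n$-ball.

For $i\le n$ let $P^i(X)$ be the primitive quotient of $H^i(X)$, regarded as a Nori motive over $E$. Let $\mathrm{Ext}^1_E$ denote extensions of such motives. For $2r\ge i+2$, the real Hodge realizations define the regulator
$$\mathrm{reg}:\mathrm{Ext}^1_E\big(\mathbb Q(-r),P^i(X)\big)\otimes\mathbb C\longrightarrow \mathcal H^i_r=\bigoplus_v\ \bigoplus_{\substack{a+b=i\\ a,b<r}}P^{a,b}(X_v).$$
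The target is the complexified primitive part of real Deligne cohomology. Its dimension is the order of the pole of the archimedean factor of $L(P^i(X),s)$ at $s=i+1-r$. Beilinson's conjecture [Be], in the form given by Deligne and Scholl [Sc], predicts that reg is onto.

**Theorem 1.1.** *If $0\le i\le n$ and $r\ge n+2$, then* reg *is onto.*

### 1.2 Results for all $r$

Let $\pi=\otimes\pi_{\mathfrak p}$ be an irreducible representation of the finite adelic unitary group, and let $\mathcal H^n_r[\pi]$ be the corresponding isotypic subspace for the Hecke algebra. We call $\pi$ tempered if every $\pi_{\mathfrak p}$ is tempered.

**Theorem 1.2.** *Let $2r\ge n+2$ and let $\pi$ be tempered. Assume*

1. *every $\pi_{\mathfrak p}$ has a nonzero local theta lift to $\mathrm U(r,r)$;*
2. *if $2r=n+2$, the partial standard $L$-function $L^S(s,\pi)$ has no pole at $s=1$.*

*Then the image of* reg *contains $\mathcal H^n_r[\pi]$.*

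**Remark.** Both assumptions are automatic if $r\ge n+1$. In every case they hold after twisting $\pi$ by a character of finite order; see Lemma 5.7.

**Corollary 1.3.** *Let $A$ be an elliptic curve over $F$ which is a quotient of the Jacobian of a Shimura curve for $B^\times/F^\times$, with $B$ a quaternion algebra. For every $r\ge2$ the regulator*
$$\mathrm{Ext}^1_F\big(\mathbb Q(-r),H^1(A)\big)\otimes\mathbb R\to H^2_{\mathcal D}(A_{/\mathbb R},\mathbb R(r))\cong\mathbb R^d$$
*is onto. In particular the Ext group has dimension at least $d=\mathrm{ord}_{s=2-r}L(A,s)$.*

This applies to every modular $A$ when $d$ is odd or $A$ has a prime of multiplicative reduction.

### 1.3 Results for $K_1$

**Theorem 1.4.** *Let $2r=n+2$ and let $\pi$ be as in Theorem 1.2. Then the image of Beilinson's regulator $\mathrm{CH}^r(X,1)\otimes\mathbb C\to\mathcal H^n_r$ contains $\mathcal H^n_r[\pi]$.*

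**Corollary 1.5.** *Let $n=2m$ and regard $X_v$ as a variety over $\overline{\mathbb Q}$. The regulator*
$$\mathrm{CH}^{m+1}(X_{v,\overline{\mathbb Q}},1)\otimes\mathbb C\to H^{m,m}(X_v)$$
*surjects onto the tempered part of $P^{m,m}(X_v)$. If $n=2$ it is onto.*

### 1.4 Outline of paper

Put $j=2r-i-1$. In Chapter 3 we transgress the Kudla–Millson cocycle $j$ times. In Chapter 4 we place $X$ at one vertex of a $(j+1)$-dimensional cube of ball quotients, and use an idempotent to remove the cohomology of the other vertices below degree $2r$. The cohomology of the cube is then an extension of the desired shape. We show that its regulator is a period of a theta lift, which is a $(0,j)$-form on a Hermitian modular variety. In Chapter 5 we prove that this form is nonzero and not $\bar\partial$-exact.

### 1.5 Motivation

Ralston's thesis [Ral] sets the goal of finding more classes in the relative Lie algebra complex of the Weil representation with nonzero image under the theta map. It also shows, by a Koszul complex, that for $\mathrm{SO}(p,q)$ with $p$ large there is no cohomology below the degree of the Kudla–Millson cocycle. We use this kind of exactness to produce cochains of lower degree. They are not cocycles, but their theta series detect the tempered middle cohomology, which lies outside the range of [BMM].

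The known results on Beilinson's conjecture for Shimura varieties rest mostly on modular units and Eisenstein classes, and hence on cusps. This is so for Beilinson's work on modular curves, that of Ramakrishnan and Kings on Hilbert modular surfaces, that of Lemma on Siegel threefolds, and that of Pollack and Shah on noncompact Picard surfaces. Ma [Ma] has proposed a construction of higher Chow cycles from Borcherds products. We also recall lecture announcements, by L. Xiao and collaborators, of theta lifts to higher Chow groups. We know of no earlier surjectivity theorem for ball quotients of arbitrary dimension, or for the elliptic curves of Corollary 1.3 in general.

Several of our devices have precedents. The first transgression occurs in [KM] and [GS]. Enlarging the space and dividing by theta series is an idea of Borcherds, used in [YZZ]. The idempotent rests on Howe's notion of rank. A relation between motivic extensions and coherent cohomology in singular weight was conjectured by Harris and Venkatesh, Horawa [Hor], and Oh.

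### 1.6 What is not proved

We do not prove injectivity of the regulator, integrality of our classes, or the formula for the leading term of the $L$-function. For $j\ge2$ we do not show that the extensions come from $K$-theory.

All the theorems use [BMM], which depends on the endoscopic classification for unitary groups, and the preprint [Su]. The preprint [Rau] is used only for the results on $K_1$.

# Chapter 2: Preliminaries

## 2.1 The Deligne complex

For a smooth projective complex variety $Z$ put
$$\mathcal D^p(Z)=\bigoplus_{\substack{a+b=p-1\\ a,b<r}}A^{a,b}(Z)\quad(p<2r),\qquad \mathcal D^{2r}(Z)=\{\text{closed }(r,r)\text{-forms}\}.$$
The differential $d_{\mathcal D}$ is $\bar\partial\partial$ on $\mathcal D^{2r-1}$. In lower degrees it is $d$ followed by projection.

Up to rescaling in each degree, this is the functorial complex computing $H^p_{\mathcal D}(Z,\mathbb R(r))\otimes\mathbb C$ for $p\le 2r$; see [Bu, §2]. The class of a cocycle is given by its harmonic projection.

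A bounded complex of smooth varieties over $E$, with finite correspondences as differentials, is a Voevodsky motive. Its cohomology groups are Nori motives whose Hodge realizations are the usual mixed Hodge structures [HM, Chapters 9 and 10].

## 2.2 Shimura varieties and special cycles

Let $\mathbb V$ be the finite adelization of our hermitian space. For each $v$ there is a hermitian space $V^{(v)}$ with finite adelization $\mathbb V$, of signature $(n,1)$ at $v$ and positive definite elsewhere. It is anisotropic because $d\ge2$, and $X_v$ is its Shimura variety.

For $\Phi\in\mathcal S(\mathbb V^r)^U$ and a hermitian $r\times r$ matrix $T$ there is a special cycle $Z(T,\Phi)\in \mathrm{CH}^r(X)_{\mathbb C}$. It is defined over $E$, and on each $X_v$ it is Kudla's cycle for $V^{(v)}$. If $W$ is totally positive definite, the maps of Shimura varieties induced by $V^{(v)}\subset V^{(v)}\oplus W$ come from a single morphism over $E$. See [Liu, §3] and [LL, §4].

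**Theorem 2.1** ([BMM]). *If $k>2q$, every automorphic representation of $\mathrm U(V^{(v)})$ contributing to $H^q(X_v)$ is, up to twist by a character, a theta lift from a unitary group in at most $q$ variables.*

## 2.3 The Weil representation

Let $G'$ be the quasi-split group $\mathrm U(r,r)$ over $F$. Fix a Hecke character $\chi$ of $E$ whose restriction to $F$ is the character of $E/F$. We normalize the Weil representation $\varpi$ by the pair $(1,\chi^{k})$. Then $\mathrm U(V^{(v)})$ acts linearly on Schwartz functions, and $\varpi$ is multiplicative in direct sums.

Let $\mathfrak H$ be the symmetric domain of $G'(F\otimes\mathbb R)$, and let $K'$ be the stabilizer of the base point. For a neat congruence group $\Gamma$ put $\mathcal M=\Gamma\backslash\mathfrak H$. Let $\omega$ be the line bundle of modular forms of parallel weight one.

At the place $v$, the Fock model is the polynomial ring $\mathcal P$ in $z'_{\alpha l},z''_{\alpha l},w'_l,w''_l$, with $1\le\alpha\le n$ and $1\le l\le r$. Put $K=\mathrm U(n)\times\mathrm U(1)$. Let $\xi_\alpha$ and $\bar\xi_\alpha$ be bases of the $(1,0)$- and $(0,1)$-covectors on the ball. After rescaling, the differentials of the relative Lie algebra complex $(\bigwedge[\xi,\bar\xi]\otimes\mathcal P)^K$ are
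$$\partial=\sum_{\alpha,l}\xi_\alpha\Big(z'_{\alpha l}w'_l-\frac{\partial^2}{\partial z''_{\alpha l}\partial w''_l}\Big),\qquad \bar\partial=\sum_{\alpha,l}\bar\xi_\alpha\Big(z''_{\alpha l}w''_l-\frac{\partial^2}{\partial z'_{\alpha l}\partial w'_l}\Big).$$
The antiholomorphic tangent vectors of $\mathfrak H$ at $v$ act by
$$L_{lm}=w'_lw''_m-\sum_\alpha\frac{\partial^2}{\partial z'_{\alpha l}\partial z''_{\alpha m}}.$$
See [KM] and [BMM]. Put
$$\varphi'_l=\sum_\alpha z'_{\alpha l}\xi_\alpha,\qquad \varphi''_l=\sum_\alpha z''_{\alpha l}\bar\xi_\alpha,\qquad \varphi=\varphi'_1\cdots\varphi'_r\,\varphi''_1\cdots\varphi''_r .$$
Then $\varphi$ is the Kudla–Millson cocycle, up to a nonzero constant.

For a cochain $\nu$, let $\theta_v(\nu,\Phi)$ be the theta series of $V^{(v)}$ formed with $\nu$ at $v$, Gaussians at the other real places, and $\Phi$ at the finite places. For $W$ totally positive and $\beta\in\mathcal S(W_f^r)$, let $\theta_\beta$ be the usual holomorphic theta series. Put $Z(\Phi)=\sum_TZ(T,\Phi)\mathbf q^T$.

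**Theorem 2.2** ([KM]). *The cohomology class of $\theta_v(\varphi,\Phi)$ is a holomorphic modular form of weight $k$. Up to a nonzero constant independent of $\Phi$, it is the class of $Z(\Phi)$ on $X_v$.*

**Theorem 2.3** ([Rau], [Liu, §3]). *The series $Z(\Phi)$ is a modular form of weight $k$ with values in a finite-dimensional subspace of $\mathrm{CH}^r(X)_{\mathbb C}$. The series $Z(\Phi\otimes\beta)$ for $\mathbb V\oplus W$ pulls back to $\theta_\beta Z(\Phi)$.*

**Theorem 2.4.** *Let $\Pi$ be an everywhere tempered automorphic representation of $\mathrm U(V^{(v)})$ whose theta lift to $\mathrm U(r-1,r-1)$ vanishes.*

1. ([GQT, §11]) *Suppose $k<2r\le2k$ and $L^S(s,\Pi)$ is holomorphic at $r-\frac n2$. For factorizable $\Psi$ in $\varpi$ and $u\in\Pi$, and for large $S$, there is $c\neq0$ such that*
$$\|\theta(\Psi,u)\|^2=c\,L^S(r-\tfrac n2,\Pi)\prod_{w\in S}\int\langle\varpi(g)\Psi_w,\Psi_w\rangle\overline{\langle\Pi_w(g)u_w,u_w\rangle}\,dg .$$
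*The integrals converge absolutely. At a finite place, the integral is not identically zero if $\Pi_w$ has a nonzero local theta lift.*
2. ([Ya]) *If $2r=n$ and the lift to $\mathrm U(r,r)$ is nonzero, then $L^S(s,\Pi)$ has a pole at $s=1$.*

# Chapter 3: The Transgression of the Kudla–Millson Cocycle

## 3.1 A universal complex

Let $\mathcal U$ be the free supercommutative algebra on odd symbols $\varphi'_l,\varphi''_l,\epsilon_{lm}$ and even symbols $w'_l,w''_l,\Omega$. The $\epsilon_{lm}$ are to be the covectors dual to the $L_{lm}$. For every $n$, the algebra $\mathcal U$ maps to $\bigwedge[\epsilon,\xi,\bar\xi]\otimes\mathcal P$, with $\Omega\mapsto\sum\xi_\alpha\bar\xi_\alpha$.

Let $\iota'_l,\iota''_l$ be the odd derivations $\partial/\partial\varphi'_l,\ \partial/\partial\varphi''_l$. By the chain rule, $\partial/\partial z'_{\alpha l}$ acts as $\xi_\alpha\iota'_l$, and similarly for $z''$. Hence $\partial$, $\bar\partial$ and $\mathbf L=\sum\epsilon_{lm}L_{lm}$ lift to the following operators on $\mathcal U$:
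$$\partial=\sum_l\Big(w'_l\varphi'_l-\Omega\,\iota''_l\frac{\partial}{\partial w''_l}\Big),\qquad \bar\partial=\sum_l\Big(w''_l\varphi''_l+\Omega\,\iota'_l\frac{\partial}{\partial w'_l}\Big),$$
$$\mathbf L=\sum_{l,m}\epsilon_{lm}\big(w'_lw''_m+\Omega\,\iota'_l\iota''_m\big).$$

**Remark.** Modulo $\Omega$, the operators $\partial$ and $\bar\partial$ are the Koszul differentials of the regular sequences $(w'_l)$ and $(w''_l)$. This is the unitary analogue of the complex $K_+$ in [Ral].

Define an odd operator $B$ and even operators $P,Q$ by
$$B=\sum\epsilon_{lm}\iota'_l\iota''_m,\qquad P=\sum\epsilon_{lm}\iota'_lw''_m,\qquad Q=-\sum\epsilon_{lm}w'_l\iota''_m .$$
The operators $B,P,Q,\mathbf L$ supercommute with one another. Since $[\varphi'_l,\iota'_m]=[\partial/\partial w'_l,w'_m]=\delta_{lm}$, and likewise for the double primes, we have the supercommutators
$$[\partial,B]=Q,\quad[\partial,P]=-\mathbf L,\quad[\partial,Q]=0,\qquad[\bar\partial,B]=P,\quad[\bar\partial,Q]=\mathbf L,\quad[\bar\partial,P]=0.\tag{3.1}$$

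## 3.2 The cochains $\nu_q$

**Definition 3.1.** Put $\nu^{s,t}=BP^sQ^t\varphi$, and
$$\nu_0=\varphi,\qquad \nu_q=\frac1{q!}\sum_{s+t=q-1}(-1)^s\nu^{s,t}\quad(q\ge1).$$

The cochain $\nu^{s,t}$ has type $(a,b)=(r-1-s,\,r-1-t)$. It has degree $t$ in $w'$ and degree $s$ in $w''$. Since $a-b=t-s$, it is $K$-invariant.

The symbols $\iota'_l$ and $w'_l$ transform alike under $K'$, as do $\iota''_l$ and $w''_l$. Hence $B,P,Q$ are $K'$-invariant, and $\nu_q$ has weight $k$, as $\varphi$ does. Note that $\nu_q$ can be nonzero even when $r>n$, in which case $\varphi$ maps to zero.

**Proposition 3.2.** *For all $q\ge0$ we have $d_{\mathcal D}\nu_{q+1}=\mathbf L\nu_q$.*

*Proof.* We have $\partial\varphi=\bar\partial\varphi=0$. By (3.1), $\bar\partial\partial B\varphi=\bar\partial Q\varphi=\mathbf L\varphi$, which is the case $q=0$. Again by (3.1),
$$\partial\nu^{s+1,t}=P^{s+1}Q^{t+1}\varphi-(s+1)\mathbf L\nu^{s,t},\qquad \bar\partial\nu^{s,t+1}=P^{s+1}Q^{t+1}\varphi+(t+1)\mathbf L\nu^{s,t}.$$
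For $s+t=q-1$, the component of $d\nu_{q+1}$ of type $(r-1-s,r-1-t)$ is therefore
$$\frac{(-1)^s}{(q+1)!}\big(\bar\partial\nu^{s,t+1}-\partial\nu^{s+1,t}\big)=\frac{(-1)^s}{q!}\mathbf L\nu^{s,t}.\qquad\square$$

Thus $\theta_v(\nu_q,\Phi)$ is a $(0,q)$-form on $\mathcal M$ with values in $\omega^k\otimes\mathcal D^{2r-q}(X_v)$. It involves only differentials from the factor of $\mathfrak H$ at $v$. The Gaussians at the other places are holomorphic vectors, so
$$d_{\mathcal D}\,\theta_v(\nu_{q+1},\Phi)=\pm\bar\partial_{\mathcal M}\,\theta_v(\nu_q,\Phi),\tag{3.2}$$
with a sign depending only on $q$.

Restriction from the ball of $V^{(v)}\oplus W$ to that of $V^{(v)}$ sets the extra $\xi_\alpha,\bar\xi_\alpha$ equal to zero. Since $\nu_q$ comes from $\mathcal U$, this gives
$$\theta_v(\nu_q,\Phi\otimes\beta)|_{X_v}=\theta_\beta\cdot\theta_v(\nu_q,\Phi).\tag{3.3}$$

We will need one coefficient of $\nu_q$.

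**Lemma 3.3.** *Let $0\le a,b<r$, and put $s=r-1-a$ and $t=r-1-b$. The coefficient of $\epsilon_{rr}\prod_{a<l<r}\epsilon_{lr}\prod_{b<m<r}\epsilon_{rm}$ in $\nu_{s+t+1}$ is a nonzero multiple of*
$$\kappa=(w'_r)^t(w''_r)^s\,\varphi'_1\cdots\varphi'_a\,\varphi''_1\cdots\varphi''_b .$$

*Proof.* A nonzero term of $BP^{s'}Q^{t'}$ contains $s'+1$ distinct operators $\iota'_l$ and $t'+1$ distinct operators $\iota''_m$. So only $(s',t')=(s,t)$ contributes. In a contributing term, each $\epsilon_{lr}$ with $l<r$ carries $\iota'_l$, and each $\epsilon_{rm}$ with $m<r$ carries $\iota''_m$.

Put $x=\sum_{a<l<r}\epsilon_{lr}\iota'_l$ and $y=\sum_{b<m<r}\epsilon_{rm}\iota''_m$. We may then replace $B$, $P$ and $-Q$ by
$$x\iota''_r+\epsilon_{rr}\iota'_r\iota''_r-\iota'_ry,\qquad w''_r(x+\epsilon_{rr}\iota'_r),\qquad w'_r(y+\epsilon_{rr}\iota''_r).$$
The three terms of $B$ contribute $s$, $1$ and $t$ times $(w'_r)^t(w''_r)^s\,x^sy^t\epsilon_{rr}\iota'_r\iota''_r$ to $BP^s(-Q)^t$. Apply this to $\varphi$. $\square$

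# Chapter 4: The Construction of the Extensions

In this chapter we prove the following theorem. Recall that $j=2r-i-1\ge1$.

**Theorem 4.1.** *There are nonzero constants $C_v$ with the following property. Let $\Phi\in\mathcal S(\mathbb V^r)^U$ be fixed by $\Gamma$. Let $Y\subset\mathcal M$ be a smooth compact subvariety of dimension $j$, and let $g\in H^0(Y,\Omega_Y^j\otimes\omega^{-k})$. Then there is*
$$\zeta\in\mathrm{Ext}^1_E(\mathbb Q(-r),H^i(X))\otimes\mathbb C$$
*whose regulator at each $v$ is the class of*
$$C_v\int_Yg\wedge\theta_v(\nu_j,\Phi)\ \in\ \mathcal D^{i+1}(X_v).$$
*If $j=1$, some element of $\mathrm{CH}^r(X,1)\otimes\mathbb C$ has the same regulators.*

## 4.1 An idempotent which removes the cohomology of low degree

Fix a totally positive hermitian space $W$ of dimension $4r$, and a prime $\mathfrak p$ of $F$ split in $E$. The group $\mathrm U(W_{\mathfrak p})=\mathrm{GL}_{4r}(F_{\mathfrak p})$ contains the block unipotent subgroup $N\cong M_{2r}(F_{\mathfrak p})$.

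Let $e$ be the measure on $N$ whose Fourier transform is the characteristic function of $\mathrm{GL}_{2r}(\mathcal O_{\mathfrak p})$. It is an idempotent supported on a compact open subgroup $J\subset N$. It is rational, because $\mathrm{GL}_{2r}(\mathcal O_{\mathfrak p})$ is stable under multiplication by $\mathbb Z_p^\times$.

**Lemma 4.2.**

1. *Let $X'$ be the Shimura variety of $\mathbb V\oplus W'\oplus W$, with $W'$ totally positive, at a level normalized by $J$. Then $eH^q(X')=0$ for $q<2r$.*
2. *For every $\tau\in\mathfrak H$ there is $\beta\in e\mathcal S(W_f^r)$ with $\theta_\beta(\tau)\ne0$.*

*Proof.* At $\mathfrak p$, the Weil representation of $\mathrm U(W)$ with a unitary group in $q$ variables is $\mathcal S(M_{4r\times q}(F_{\mathfrak p}))$, up to a character. Take the Fourier transform in half of the rows. Then $e$ becomes multiplication by the characteristic function of
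$$\{(x,y)\in M_{2r\times q}^2:\ y\,{}^tx\in\mathrm{GL}_{2r}(\mathcal O_{\mathfrak p})\}.$$
This set is empty exactly when $q<2r$.

So for $q<2r$ the idempotent $e$ kills the Weil representation of any space having $W$ as a summand. It therefore kills every twist of a quotient of that representation. Theorem 2.1 now gives (1).

For $q=2r$ we obtain a nonzero $\beta_{\mathfrak p}\in e\mathcal S(W_{\mathfrak p}^r)$. Choose $y\in W^r$ with $\beta_{\mathfrak p}(y)\neq0$. Away from $\mathfrak p$, take characteristic functions of neighborhoods shrinking to $y$. By dominated convergence, $\theta_\beta(\tau)$ tends to the single nonzero term indexed by $y$. This proves (2). $\square$

The space $e\mathcal S(W_f^r)$ is stable under $\Gamma$, and $Y$ is compact. So it has a finite-dimensional $\Gamma$-stable subspace whose theta series have no common zero above $Y$.

Shrink $\Gamma$ so that it fixes this subspace, and pull back $Y$ and $g$. This only multiplies the integral in Theorem 4.1 by an integer. Since $\dim Y=j$, general members $\beta_0,\dots,\beta_j$ of the subspace give sections $\theta_l=\theta_{\beta_l}$ of $\omega^{4r}$ with no common zero on $Y$.

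## 4.2 A cube of ball quotients

Let $\mathbf I=\{0,\dots,j\}$. For $l\in\mathbf I$ let $(W_l,J_l,e_l)$ be a copy of $(W,J,e)$. For $I\subset\mathbf I$ put
$$\mathbb V_I=\mathbb V\oplus\bigoplus_{l\in I}W_l,\qquad\Phi_I=\Phi\otimes\bigotimes_{l\in I}\beta_l,\qquad e_I=\prod_{l\in I}e_l .$$
Choose a sufficiently small level for $\mathbb V_{\mathbf I}$ which is normalized by all the $J_l$ and fixes $\Phi_{\mathbf I}$. Intersecting it with each $\mathrm U(\mathbb V_I)$ gives a commutative cube of Shimura varieties $X_I$ over $E$. The variety $X_\emptyset$ is a finite cover of $X$. By the trace map, it suffices to construct $\zeta$ on $X_\emptyset$.

Restriction from $X_{I\cup l}$ to $X_I$ commutes with $e_I$. Hence the restrictions, with the usual signs $\mathrm{sgn}(l,I)$, define a complex of motives
$$C:\qquad e_{\mathbf I}R\Gamma(X_{\mathbf I})\to\bigoplus_{|I|=j}e_IR\Gamma(X_I)\to\cdots\to R\Gamma(X_\emptyset)$$
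in degrees $0,\dots,j+1$. Let $C^+$ be the quotient obtained by omitting the last term.

By Lemma 4.2, $H^q(C^+)=0$ for $q<2r$, and
$$\mathcal T:=H^{2r}(C^+)=\ker\Big(e_{\mathbf I}H^{2r}(X_{\mathbf I})\to\bigoplus_{|I|=j}e_IH^{2r}(X_I)\Big).$$
The map $\mathcal T\to H^{i+1}(X_\emptyset)$ vanishes by weights. We obtain an exact sequence of Nori motives
$$0\to H^i(X_\emptyset)\to H^{2r}(C)\to\mathcal T\to0.\tag{4.1}$$

Since $H^{2r-1}(C^+)=0$, the group $H^{2r}_{\mathcal D}(C^+_v,\mathbb R(r))$ is the space of real $(r,r)$-classes in $\mathcal T_v$. Consider the connecting homomorphism
$$H^{2r}_{\mathcal D}(C^+_v,\mathbb R(r))\to H^{i+1}_{\mathcal D}(X_{\emptyset,v},\mathbb R(r)).\tag{4.2}$$
It sends a class to the difference between a real lift and a lift to $F^r$ in (4.1). Up to sign, this is the regulator of the corresponding pull-back of (4.1).

## 4.3 The Koszul complex of the theta series

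Put
$$\mathcal K^{p,q}=\bigoplus_{|I|=p}A^{0,q}(Y,\omega^{k+4rp}).$$
Let $\delta:\mathcal K^{p,q}\to\mathcal K^{p+1,q}$ be the Koszul differential of $\theta_0,\dots,\theta_j$. It commutes with $\bar\partial$. Let $\varrho$ be contraction with the smooth sections $\bar\theta_l/\sum_m|\theta_m|^2$ of $\omega^{-4r}$. Then $\delta\varrho+\varrho\delta=1$.

Define continuous functionals $\eta_0$ on $\mathcal K^{0,j}$, and $\eta_p$ on $\mathcal K^{p,j+1-p}$ for $1\le p\le j+1$, by
$$\eta_0(u)=\int_Yg\wedge u,\qquad\eta_1=\eta_0\varrho,\qquad\eta_{p+1}=\eta_p\bar\partial\varrho .$$

**Lemma 4.3.** *We have $\eta_1\delta=\eta_0$, and $\eta_{p+1}\delta=\eta_p\bar\partial$ for $1\le p\le j$.*

*Proof.* The first equality holds because $\varrho\delta=1$ on $\mathcal K^{0,j}$. For the second,
$$\eta_{p+1}\delta=\eta_p\bar\partial-\eta_p\delta\bar\partial\varrho.$$
If $p=1$, the last term is $\eta_0\bar\partial\varrho$, which vanishes by Stokes' theorem. If $p>1$, it is $\eta_{p-1}\bar\partial^2\varrho=0$ by induction. $\square$

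We now prove Theorem 4.1.

*Proof.* For $I\ne\emptyset$ let $\eta_I$ be the $I$-component of $\eta_{|I|}$. Put
$$c_I=\eta_I\big(\theta_v(\nu_{j+1-|I|},\Phi_I)|_Y\big)\in e_I\mathcal D^{i+|I|}(X_{I,v}).$$
For $1\le|I|\le j$, equations (3.2) and (3.3) and Lemma 4.3 give
$$d_{\mathcal D}c_I=\pm\eta_I\bar\partial\,\theta_v(\nu_{j-|I|},\Phi_I)=\pm\sum_{l\notin I}\mathrm{sgn}(l,I)\,c_{I\cup l}|_{X_{I,v}} .$$
The outer sign depends only on $|I|$. So, after a change of signs, $(c_I)$ is a cocycle of degree $2r$ in the Deligne complex of $C_v^+$. Its image under (4.2) is, up to sign,
$$\sum_lc_{\{l\}}|_{X_{\emptyset,v}}=\eta_1\delta\,\theta_v(\nu_j,\Phi)=\int_Yg\wedge\theta_v(\nu_j,\Phi).$$

It remains to show that the class of $c_{\mathbf I}$ is algebraic. On the finite-dimensional space of holomorphic modular forms of weight $k+4r(j+1)$ for $\Gamma$, the functional $\eta_{\mathbf I}$ is a finite combination of Fourier coefficients, say with weights $b_T$. Put
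$$z=\sum_Tb_TZ(T,\Phi_{\mathbf I})\in e_{\mathbf I}\mathrm{CH}^r(X_{\mathbf I})_{\mathbb C}.$$
This cycle does not depend on $v$. By Theorem 2.2, its class on $X_{\mathbf I,v}$ is a fixed nonzero multiple of $[c_{\mathbf I}]$. Hence $z$ defines an element of $\mathrm{Hom}_E(\mathbb Q(-r),\mathcal T)\otimes\mathbb C$. Let $\zeta$ be the pull-back of (4.1) along it. The resulting constants $C_v$ do not depend on $\Phi$, $Y$, $g$ or the $\beta_l$.

Now let $j=1$. By Theorem 2.3, $z=\eta_{\mathbf I}(Z(\Phi_{\mathbf I}))$. Its restriction to $X_{\{0\}}$ is therefore
$$\eta_{\mathbf I}\big(\theta_1Z(\Phi_{\{0\}})\big)=\pm\eta_{\{0\}}\bar\partial Z(\Phi_{\{0\}})=0$$
in the Chow group. The same holds for $X_{\{1\}}$. So $z$ lifts to the motivic cohomology of $C^+$ in degree $2r$ and weight $r$. The connecting homomorphism sends a lift to $\mathrm{CH}^r(X_\emptyset,1)\otimes\mathbb C$, and it commutes with the regulator. $\square$

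# Chapter 5: Nonvanishing of the Regulator

Throughout this chapter we are in one of two cases.

- **Case A.** $r\ge k+1$, $i\le n$, and $\pi$ is arbitrary.
- **Case B.** $i=n$, so $j=2r-k$, and $\pi$ is as in Theorem 1.2.

Let $\alpha=(\alpha_v)\in\mathcal H^i_r[\pi]$ be a nonzero collection of primitive harmonic forms generating an irreducible Hecke module. Using the $L^2$ product on $X_v$, put
$$f_v(\Phi)=\langle\theta_v(\nu_j,\Phi),\alpha_v\rangle,\qquad f(\Phi)=\sum_vC_vf_v(\Phi).$$
By (3.2), these are $\bar\partial$-closed $(0,j)$-forms with values in $\omega^k$. We regard them also as automorphic forms on $G'(\mathbb A)$.

## 5.1 The form $f$ is nonzero

Choose $v$ and a type $(a,b)$ with $\alpha_v^{a,b}\neq0$. Write $V=V^{(v)}$ and $G=\mathrm U(V)$. The form $\alpha_v^{a,b}$ generates an irreducible automorphic representation $\Pi$ of $G$, trivial at the other real places.

By [VZ], and up to replacing all types by their duals, the lowest $K$-type of $\Pi_v$ has highest weight
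$$\mu=(1^a,0^{n-a-b},(-1)^b;\,b-a).$$
The other highest weights are obtained by raising the first $a$ entries and lowering the last $b$ entries for $\mathrm U(n)$, keeping the sum of all entries zero. If $a+b=n$, then $\Pi_v$ is a discrete series representation.

**Lemma 5.1.** *Some theta lift of $\Pi$ to $G'$ has a nonzero $T$-th Fourier coefficient with $T_{rr}$ negative at $v$.*

*Proof.* Since $V$ is anisotropic, the vectors $\mathbf x\in V^r$ with a given Gram matrix $T$ form at most one orbit. By unfolding, the $T$-th coefficient is nonzero for some data exactly when $\Pi$ has a nonzero period over the stabilizer $G_{\mathbf x}$. After a change of basis of $E^r$, it is enough to find such an $\mathbf x$ whose span contains a vector negative at $v$.

If $r\ge k$, take $\mathbf x$ spanning $V$. Then $G_{\mathbf x}$ is trivial.

If the lift of $\Pi$ to $\mathrm U(r-1,r-1)$ is nonzero, the period is nonzero for some $\mathbf x'\in V^{r-1}$. Append a vector negative at $v$. The period over $G_{\mathbf x'}$ is an integral of translates of the period over the smaller stabilizer, so the latter is also nonzero.

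In the remaining situation we are in Case B, we have $r\le n$, and Theorem 2.4(1) applies. If $2r>n+2$, the $L$-value is a convergent Euler product, hence nonzero. If $2r=n+2$, it is nonzero by base change [La] and the theorem of Jacquet and Shalika [JS]. The integrals at the finite places are nonzero for suitable data, by assumption (1) of Theorem 1.2. At the compact real places take Gaussians.

At $v$, take $\Psi_v$ compactly supported in the open set where the Gram matrix has signature $(r-1,1)$. There $G_v$ acts properly, with stabilizer $\mathrm U(n+1-r)$. For a local section $T\mapsto\mathbf x_T$ and a positive smooth measure $dT$, the local integral equals
$$\int_T\Big\|\int_{G_v}\overline{\Psi_v(g^{-1}\mathbf x_T)}\,\Pi_v(g)u_v\,dg\Big\|^2dT .$$
This is nonzero for suitable $\Psi_v$ and $u_v$ if $\Pi_v$ has a vector fixed by $\mathrm U(n+1-r)$. By the branching law, the $\mathrm U(n)$-type $(1^a,(-1)^b)$ has such a vector when $a,b\le r-1$, as is the case here.

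Both sides of the inner product formula are continuous in $\Psi_v$, so $\theta(\Psi,u)\neq0$. Since $G'(F)$ is dense in $G'(F_v)$, this function is nonzero at a point whose component at $v$ is $1$. At that point, only matrices $T$ of signature $(r-1,1)$ at $v$ occur in the Fourier expansion. $\square$

**Proposition 5.2.** *We have $f(\Phi)\neq0$ for some $\Phi\in\mathcal S(\mathbb V^r)^U$.*

*Proof.* Since $j\ge1$, the forms $f_v$ for different $v$ involve different differentials and cannot cancel. Since $\alpha$ is $U$-invariant, averaging $\Phi$ over $U$ does not change them. So suppose that $f_v(\Phi)=0$ for all $\Phi$. Then the theta lift of $\alpha_v^{a,b}$ formed with the cochain $\kappa$ of Lemma 3.3 is always zero.

Assume $t\ge s$, the other case being symmetric. Since $a,b<r$,
$$\kappa=L_{rr}^s\kappa_0,\qquad \kappa_0=(w'_r)^{a-b}\varphi'_1\cdots\varphi'_a\varphi''_1\cdots\varphi''_b .$$
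The coefficient of the primitive form $\xi_1\cdots\xi_a\bar\xi_{n-b+1}\cdots\bar\xi_n$ in $\kappa_0$ is
$$(w'_r)^{a-b}\det(z'_{\alpha l})_{\alpha,l\le a}\ \det(z''_{\alpha l})_{\alpha>n-b,\ l\le b}.$$
This is a nonzero joint harmonic of type $\mu$.

The degree in $\mathcal P$ of a $K$-type $(\lambda;c)$ is $\sum|\lambda_\alpha|+|c|$. If $c=-\sum\lambda_\alpha$, this is twice the larger of the sum of the positive $\lambda_\alpha$ and the absolute sum of the negative ones. So $\mu$ has minimal degree, namely $2\max(a,b)$, among the $K$-types of $\Pi_v$.

For such a type, Howe proves that the image of its joint harmonics generates the $(\mathfrak g_v,K)$-coinvariants of $\mathcal P\otimes\overline\Pi_v$ over $\mathfrak g'_v$. He also proves that these harmonics are irreducible under $K\times K'_v$; see [Ho, §§3–4]. Hence the image of $\kappa_0$ generates the coinvariants. At the compact places the Gaussian generates the invariants.

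In any $\mathfrak g'_v$-module, the vectors killed by a power of $L_{rr}$ form a submodule. Therefore every theta lift of $\Pi$ formed with Fock vectors is killed by a power of $L_{rr}$.

Since Fock vectors are dense, Lemma 5.1 gives such a lift whose $T$-th coefficient is nonzero at the identity. Restrict this coefficient to the copy of $\mathrm{SL}_2(\mathbb R)$ at $v$ with lowering operator $L_{rr}$. Take a nonzero weight component, and then its last nonzero image under the powers of $L_{rr}$. In classical terms this image is a nonzero multiple of $e^{2\pi iT_{rr}\tau}$. As $T_{rr}<0$, this contradicts moderate growth. $\square$

## 5.2 The form $f$ is not exact

The form $f$ is usually not cuspidal, so we must control the Eisenstein series.

For $1\le h\le r$ let $R_h\subset G'$ be the stabilizer of an isotropic subspace of dimension $h$. Let $a_t$, for $t>0$, be the scalar $t$ in its factor $\mathrm{GL}_h$ at every real place. The square root of the modulus character takes the value $t^{dh(2r-h)}$ at $a_t$. Put $h_0=r$ in Case A and $h_0=j-1$ in Case B.

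**Lemma 5.3.** *The constant term of $f$ along $R_h$ vanishes for $h>h_0$, and $f$ is square integrable.*

*Proof.* Since $V^{(v)}$ is anisotropic, the constant term along $R_h$ retains only the terms with $x_1=\dots=x_h=0$. It is therefore a theta lift to $\mathrm U(r-h,r-h)$, on which $a_t$ acts by $t^{dhk}$.

In Case B this lift vanishes if $2(r-h)\le n-1$. Otherwise the Satake parameters of $\pi$ at split places would contain a segment of length $k-2(r-h)\ge2$, contradicting temperedness. So a nonzero constant term has $2h\le j+1$. For $j\ge2$ this gives $h\le j-1$. For $j=1$, the value $h=1$ is excluded by Theorem 2.4(2) and assumption (2) of Theorem 1.2.

In both cases $h\le h_0$ implies $k<2r-h$. All exponents are then negative, and Langlands' criterion applies. $\square$

Let $\mathfrak q=\mathfrak k'+\mathfrak p'_-$, and let $\chi_k$ be the character of $\mathfrak q$ of weight $k$. For a $(\mathfrak g',K')$-module $\mathcal F$ write
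$$H^q(\mathcal F)=H^q(\mathfrak q,K';\mathcal F\otimes\chi_k^{-1}).$$

**Lemma 5.4.** *Let $\mathcal F=\mathrm{Ind}_{R_h}^{G'}\rho$, with unnormalized induction. Suppose the generalized eigencharacters $t^{\gamma}$ of $a_t$ on $\rho$ satisfy $\mathrm{Re}\,\gamma\ge dh(2r-h)$. Then $H^q(\mathcal F)=0$ for $q<dh(2r-k-h)$.*

*Proof.* Let $\mathfrak r$ be the complexified Lie algebra of $R_h(F\otimes\mathbb R)$, let $\mathfrak n$ be its nilradical, and put $\mathfrak b=\mathfrak r\cap\mathfrak q$. By the Iwasawa decomposition, evaluation at the identity identifies the complex for $\mathcal F$ with
$$C^\bullet(\mathfrak b,K'\cap R_h;\rho\otimes\chi_k^{-1}).$$
Here the induction at the finite places is absorbed into $\rho$.

An element of $\mathfrak r$ lies in $\mathfrak b$ when its holomorphic vector field vanishes at the base point. The generator of $a_t$ has eigenvalues $1$ and $2$ on $\mathfrak n$. The second eigenspace is central in $\mathfrak n$ and consists of the complex translations of the first $h\times h$ block of $\tau$. It meets $\mathfrak b$ trivially.

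Subtracting a scalar translation from the generator of $a_t$ gives an element $\mathsf H\in\mathfrak b$ centralized by $K'\cap R_h$. By the above, its eigenvalues on $\mathfrak b$ lie in $\{0,1\}$. Also $\chi_k(\mathsf H)=dhk$, since the constant function of weight $k$ lifts to $t^{dhk}$ on $a_t$.

By Cartan's homotopy formula, $\mathsf H$ acts trivially on cohomology. So $H^q(\mathcal F)\neq0$ forces $\gamma-dhk\in\{0,\dots,q\}$ for some $\gamma$. $\square$

Let $\overline{\mathcal M}$ be a smooth projective toroidal compactification, and extend $\omega$ to it canonically.

**Proposition 5.5.** *For some $\Phi$, the restriction of $f(\Phi)$ to $\mathcal M$ is the Dolbeault representative of the restriction of a nonzero class in $H^j(\overline{\mathcal M},\omega^k)$.*

*Proof.* By [Su], the coherent cohomology of the canonical extension on the full Shimura variety is $H^\bullet$ of the space of automorphic forms. This is compatible with Dolbeault representatives. Translating $\Phi$ by $G'(\mathbb A_f)$ permutes the components. So it suffices to show that a nonzero $f=f(\Phi)$ is not exact in the complex of automorphic forms.

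Consider the automorphic forms with the generalized infinitesimal character determined by $\chi_k$, the only one that supports cohomology. Let $\mathcal A$ be the subspace whose constant terms along $R_h$ vanish for $h>h_0$. It is a direct summand, by the decomposition according to cuspidal support. Let $\mathcal A^2$ be its square integrable part.

The representations generated by $\alpha$ have trivial infinitesimal character. Their theta lifts therefore have the infinitesimal character of the Gaussian of a definite space of dimension $k$, which is a holomorphic vector of weight $k$. By Lemma 5.3, $f$ has coefficients in $\mathcal A^2$.

By the formula of Okamoto and Ozeki, the $\bar\partial$-Laplacian is a multiple of the Casimir operator plus a constant. It vanishes on that holomorphic vector, and so it vanishes on $f$. As $\mathcal A^2$ is unitary, the class of $f$ in $H^j(\mathcal A^2)$ is nonzero.

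By Franke's theorem [Fr, Theorem 14], $\mathcal A/\mathcal A^2$ has a finite filtration with the following quotients. They are sums of direct summands of modules induced from proper parabolic subgroups, with real exponents in the closed positive chamber. By induction in stages, these induced modules are as in Lemma 5.4, with $1\le h\le h_0$. For such $h$,
$$dh(2r-k-h)\ge\begin{cases}2r&\text{in Case A,}\\ 2(j-1)&\text{in Case B.}\end{cases}$$
In Case B such an $h$ exists only if $j\ge2$. So the bound exceeds $j-1$ in both cases. Thus $H^{j-1}(\mathcal A/\mathcal A^2)=0$, and $H^j(\mathcal A^2)$ injects into $H^j(\mathcal A)$. $\square$

**Lemma 5.6.** *There is a smooth compact $Y\subset\mathcal M$ of dimension $j$ such that $H^j(\overline{\mathcal M},\omega^k)\to H^j(Y,\omega^k)$ is injective.*

*Proof.* Let $D=\dim\mathcal M$. Choose $m>k$ so that $\omega^m$ is very ample on the Baily–Borel compactification. The boundary there has codimension $d(2r-1)>j$. So $D-j$ general sections of $\omega^m$ cut out a smooth $Y$ which misses the boundary.

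On $\overline{\mathcal M}$ the bundle $\omega$ is nef and big. By the Kawamata–Viehweg theorem, $H^q(\overline{\mathcal M},\omega^{k-pm})=0$ for $q<D$ and $p\ge1$. The Koszul resolution of the ideal $\mathcal I_Y$ then gives $H^j(\overline{\mathcal M},\mathcal I_Y\otimes\omega^k)=0$. $\square$

## 5.3 Proofs of the theorems

We now prove Theorems 1.1, 1.2 and 1.4.

*Proof.* The image of the regulator is a submodule of the semisimple Hecke module $\mathcal H^i_r$. Suppose it does not contain $\mathcal H^i_r[\pi]$. Then it is orthogonal to some $\alpha$ as at the beginning of this chapter.

Choose $\Phi$ by Proposition 5.5 and $Y$ by Lemma 5.6. By Serre duality on $Y$, there is $g\in H^0(Y,\Omega^j_Y\otimes\omega^{-k})$ with $\int_Yg\wedge f(\Phi)\neq0$. For the class $\zeta$ of Theorem 4.1,
$$\langle\mathrm{reg}\,\zeta,\alpha\rangle=\int_Yg\wedge f(\Phi)\neq0 .$$
This is a contradiction. When $j=1$, the same argument applies to the class in $\mathrm{CH}^r(X,1)\otimes\mathbb C$. $\square$

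**Lemma 5.7.** *Let $\pi$ be tempered and occur in $\mathcal H^n_r$, with $2r\ge n+2$. There is an automorphic character $\psi$ of $\mathrm U(1)$, of finite order and trivial at infinity, such that $\pi\otimes(\psi\circ\det)$ satisfies the assumptions of Theorem 1.2.*

*Proof.* The local lift is nonzero at split places, and wherever all data are unramified. At a nonsplit place it is nonzero if the parameter has no inertia invariants [AG, Theorem 4.1].

Let $\Sigma$ be a nonempty finite set of nonsplit primes containing all those where the data ramify. The compact group $\mathrm U(1)(F_\Sigma\times F_\infty)$ embeds in $\mathrm U(1)(F)\backslash\mathrm U(1)(\mathbb A)$. So there are infinitely many $\psi$, trivial at infinity, which are so ramified on $\Sigma$ that the twisted parameters have no inertia invariants there.

At a nonsplit prime outside $\Sigma$, either $\psi$ is trivial or the twisted parameter again has no inertia invariants. This gives assumption (1). Finally, the base change of $\pi$ has finitely many one-dimensional isobaric summands, so only finitely many $\psi$ produce a pole. $\square$

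*Proof of Corollary 1.5.* Apply Theorem 1.4 to $\pi\otimes(\psi\circ\det)$ on a finite cover. Over $\overline{\mathbb Q}$, the image of the regulator is stable under multiplication by locally constant functions, in particular by $\psi^{-1}\circ\det$. Taking the trace to $X$ proves the first assertion.

If $n=2$, all of $P^{1,1}$ is tempered, by Rogawski's classification [Ro] and [Ca]. The complement of $P^{1,1}$ is spanned by the canonical classes of the components. These are multiples of regulators of decomposable classes. $\square$

*Proof of Corollary 1.3.* Choose a CM field $E$ splitting $B$, and regard $B$ as a hermitian plane over $E$. Its unitary group has adjoint group $B^\times/F^\times$. Hence, for some level, there is a morphism $X\to A_E$ which is nonconstant on some component. So $H^1(A_E)$ is a direct summand of $H^1(X)$.

All of $H^1(X)$ is tempered [Bl], and $r\ge2=n+1$. By Theorem 1.2 the regulator for $H^1(X)$ is onto, and hence so is that for $H^1(A_E)$. The trace from $E$ to $F$ commutes with the regulator and is onto in Deligne cohomology. $\square$

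# Bibliography

[AG] H. Atobe and W. T. Gan, *Local theta correspondence of tempered representations and Langlands parameters*, Invent. Math. **210** (2017).

[Be] A. Beilinson, *Higher regulators and values of L-functions*, J. Soviet Math. **30** (1985).

[BMM] N. Bergeron, J. Millson and C. Moeglin, *The Hodge conjecture and arithmetic quotients of complex balls*, Acta Math. **216** (2016).

[Bl] D. Blasius, *Hilbert modular forms and the Ramanujan conjecture*, in Noncommutative Geometry and Number Theory, Vieweg (2006).

[Bu] J. I. Burgos, *Arithmetic Chow rings and Deligne–Beilinson cohomology*, J. Algebraic Geom. **6** (1997).

[Ca] A. Caraiani, *Local-global compatibility and the action of monodromy on nearby cycles*, Duke Math. J. **161** (2012).

[Fr] J. Franke, *Harmonic analysis in weighted $L_2$-spaces*, Ann. Sci. École Norm. Sup. **31** (1998).

[GQT] W. T. Gan, Y. Qiu and S. Takeda, *The regularized Siegel–Weil formula (the second term identity) and the Rallis inner product formula*, Invent. Math. **198** (2014).

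[GS] L. Garcia and S. Sankaran, *Green forms and the arithmetic Siegel–Weil formula*, Invent. Math. **215** (2019).

[Hor] A. Horawa, *Motivic action on coherent cohomology of Hilbert modular varieties*, arXiv:2009.14400.

[Ho] R. Howe, *Transcending classical invariant theory*, J. Amer. Math. Soc. **2** (1989).

[HM] A. Huber and S. Müller-Stach, *Periods and Nori Motives*, Springer (2017).

[JS] H. Jacquet and J. Shalika, *A non-vanishing theorem for zeta functions of $\mathrm{GL}_n$*, Invent. Math. **38** (1976).

[KM] S. Kudla and J. Millson, *Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables*, Publ. Math. IHÉS **71** (1990).

[La] J.-P. Labesse, *Changement de base CM et séries discrètes*, in On the Stabilization of the Trace Formula, International Press (2011).

[LL] C. Li and Y. Liu, *Chow groups and L-derivatives of automorphic motives for unitary groups*, Ann. of Math. **194** (2021).

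[Liu] Y. Liu, *Arithmetic theta lifting and L-derivatives for unitary groups, I*, Algebra Number Theory **5** (2011).

[Ma] S. Ma, *Borcherds products approximating Gersten complex*, arXiv:2601.13643.

[Ral] J. Ralston, *The Relative Lie Algebra Cohomology of the Weil Representation*, thesis, University of Maryland, arXiv:1505.00222.

[Rau] M. Raum, *The Geometric Unitary Kudla Conjecture*, arXiv:2603.04282.

[Ro] J. Rogawski, *Automorphic Representations of Unitary Groups in Three Variables*, Ann. of Math. Studies **123** (1990).

[Sc] A. Scholl, *Remarks on special values of L-functions*, in L-functions and Arithmetic, Cambridge University Press (1991).

[Su] J. Su, *Coherent cohomology of Shimura varieties and automorphic forms*, arXiv:1810.12056.

[VZ] D. Vogan and G. Zuckerman, *Unitary representations with non-zero cohomology*, Compositio Math. **53** (1984).

[Ya] S. Yamana, *L-functions and theta correspondences*, Invent. Math. **196** (2014).

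[YZZ] X. Yuan, S. Zhang and W. Zhang, *The Gross–Kohnen–Zagier theorem over totally real fields*, Compos. Math. **145** (2009).
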